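\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{{}^{\ast}\!F}
\newcommand{\ZZ}{{}^{\ast}\mathbb{Z}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\occ}{\operatorname{occ}}
\newcommand{\pow}{\operatorname{pow}}

\title{On linear time recognition of verbal and definable subsets in a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a non-abelian free group of finite rank. We prove that every first-order formula is equivalent in $F$ to a quantifier-free formula in the group operations and a few standard operations on words. Hence every definable subset of $F^n$, in particular every verbal set $w[F]$, is recognized in linear time. The algorithm can be computed from the formula, and its dependence on the formula cannot be elementary.
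\end{abstract}

\tableofcontents

\section{Introduction}
\label{se:intro}

This paper is about the complexity of verbal sets, and more generally of first-order definable sets, in a non-abelian free group $F$ of finite rank. Our main result is that each of these sets, viewed as a language of reduced words, is recognized by a deterministic Turing machine in linear time. The reason is structural: all quantifiers can be removed from a group formula at the price of using standard operations on words. The same fact gives polynomial time when the input is compressed by straight-line programs.

We identify elements of $F$ with reduced words and consider the following operations:
\begin{itemize}
\item $u\wedge v$ is the longest common prefix of $u$ and $v$;
\item $\pi_k(u)$, for $k=2,3,\ldots$, is the prefix of $u$ of length $\lfloor |u|/k\rfloor$;
\item $\occ(u,v)$ is the prefix of $v$ that precedes the first occurrence of $u$ in $v$ (it is $1$ if there is no occurrence);
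\item $\pow(u,v)=u^{\lfloor |v|/|u|\rfloor}$ (it is $1$ if $u=1$).
\end{itemize}
A {\em term} is an expression built from variables and elements of $F$ by multiplication, inversion and these operations. We show that every formula of the language of groups, with constants from $F$, is equivalent in $F$ to a Boolean combination of equations between terms (Theorem \ref{th:qe}).

For the set $w[F]$ of values of a word $w$ the result is very concrete. There are finitely many tuples of terms $t_1,\ldots,t_m$ such that $g\in w[F]$ if and only if $g=w(t_i(g))$ for some $i$. Thus one needs to test only a bounded number of explicit candidates for a solution of $w(x)=g$, however long $g$ is.

Myasnikov and Roman'kov \cite{MR} proved that proper verbal subsets of $F$ are not rational, and asked for their place in the hierarchy of formal languages. Ciobanu, Diekert and Elder \cite{CDE} showed that solution sets of equations in $F$, and hence verbal sets, are EDT0L languages. The study of the membership problem goes back to the description of commutators by Wicks \cite{Wic}. For quadratic words it leads to polynomial time algorithms whose degree grows with the genus \cite{Ols,GL}, and Heuer \cite{Heu} proved that the problem is NP-complete when the genus is part of the input. Ciobanu \cite{Cio} gave a polynomial time algorithm for words in two variables. We know of no earlier polynomial bound whose degree is independent of $w$, even for products of commutators.

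The structure of definable sets is governed by the work of Sela \cite{Sel6} and of Kharlampovich and Myasnikov \cite{KM1,KM2} on Tarski's problems. They reduce every formula to Boolean combinations of formulas with two blocks of quantifiers. We use this reduction, together with Sela's theorem that Diophantine sets are equational \cite{Sel8}. The closest earlier result is in \cite{Sel3}: rigid and shortest strictly solid solutions of a system with parameters are products of boundedly many subwords of the parameters. This leaves polynomially many possibilities for the subwords, and our main task is to dispense with the search among them.

We do this by descending through the scales of length, using the fact that a long repeated subword can be aligned in only a few essentially different ways. In combinatorics on words this idea was used by Bulteau and Komusiewicz \cite{BK}. The other tools are the shortening argument of Rips and Sela \cite{RS}, Dunwoody's tracks \cite{Dun}, and a bound on the number of scales of the kind used by Guirardel in \cite{Gui1}.

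The exposition runs as follows. In Section \ref{se:pre} we introduce a nonstandard free group and the real trees attached to it. Section \ref{se:dio} quotes the results on first-order theory and defines dense subgroups. In Section \ref{se:sub} we prove that the subwords of a tuple generate a dense subgroup. In Section \ref{se:clo} we prove the same for the values of terms. The main results, and a matching limitation on their uniformity, are in Section \ref{se:main}.

\section{Preliminaries}
\label{se:pre}

We write $|g|$ for the length of $g\in F$ and $\|g\|$ for its cyclically reduced length. Elements of $F$ are vertices of the Cayley tree, and $[g,h]$ is the segment between two of them. A {\em root} is a non-trivial cyclically reduced word which is not a proper power. We use two classical facts about periodic words:
\begin{itemize}
\item the axes of non-commuting elements $g,h$ share fewer than $\|g\|+\|h\|$ edges;
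\item distinct translates of the axis of a root $c$ share fewer than $|c|$ edges.
\end{itemize}
We also fix a Schottky embedding $F\le SL_2(\mathbb Z)$ without parabolic elements. For some constant $\kappa$ and all $g\ne 1$ one has
\begin{equation}\label{eq:trace}
\kappa^{-1}\|g\|\le \log|\operatorname{tr} g|\le \kappa\|g\| .
\end{equation}

Words can be coded by numbers, so $F$ and the operations above are interpreted in arithmetic. Let $\mathcal T$ consist of Peano arithmetic and the translations of all group sentences, with constants, that are true in $F$. We also put into $\mathcal T$ the finitely many classical facts about words and matrices used below, such as (\ref{eq:trace}). The theory $\mathcal T$ is true. It is recursively enumerable, since the theory of $F$ with constants is decidable \cite{KM1}.

Until Section \ref{se:main} we fix an $\aleph_1$-saturated model of $\mathcal T$, with ring of integers $\ZZ$ and group of reduced words $\FF$. A reader who is not interested in computing the terms may take an ultrapower. Sets definable in this model with parameters are called {\em internal}, and they satisfy the induction principle. The words of finite length form the subgroup $F$. The centralizer of a non-trivial element has the form
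$$Z(c)=\{c^k\mid k\in\ZZ\}.$$
For $N>0$ we write $M=O(N)$ if $M/N$ is finite, and $M\ll N$ if $M/N$ is infinitesimal. Products, terms, systems of equations and generated subgroups are always understood in the ordinary, finite sense.

The group $\FF$ embeds in $SL_2(\ZZ)$. Therefore it is equationally Noetherian \cite{Bry}: its algebraic sets satisfy the descending chain condition.

\begin{lemma}
\label{le:scales}
Suppose that an $r$-generated subgroup of $\FF$ contains elements with $\|g_1\|\gg\|g_2\|\gg\cdots\gg\|g_j\|\gg1$. Then $j\le 4r$.
\end{lemma}

\begin{proof}
Evaluate a non-zero integer polynomial at the traces of $g_1,\ldots,g_j$. By (\ref{eq:trace}) its lexicographically leading monomial is infinitely larger than the others. So these traces are algebraically independent. They lie in the ring generated by the $4r$ entries of the generators.
\end{proof}

Let $b$ be a finite tuple in $\FF$. A {\em piece} is a letter or a subword of some $b_i^{\pm1}$. Let $|g|_b\in\ZZ$ be the least number of pieces into which the word $g$ can be cut. The elements with finite $|g|_b$ form the subgroup $H(b)$ generated by the pieces.

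Let $\mu$ be either $|\cdot|$ or $|\cdot|_b$. If there is no cancellation in $uv$, then
$$\mu(u)+\mu(v)-1\le\mu(uv)\le\mu(u)+\mu(v).$$
For infinite $N$ put
$$\mathcal O=\{g\in\FF\mid \mu(g)=O(N)\},\qquad d(g,h)=\operatorname{st}\bigl(\mu(g^{-1}h)/N\bigr),$$
where $\operatorname{st}$ denotes the standard part. The subgroup $\mathcal O$ is closed under taking subwords, and the pseudometric $d$ is additive along segments of the Cayley tree. Hence the associated metric space $T=T(\mu,N)$ is an $\mathbb R$-tree, on which $\mathcal O$ acts by isometries. Segments project onto segments, and two projections share an arc of given length exactly when the segments share a part of that $d$-length. We denote the image of $1$ by $o$, and the translation length of $g$ in $T$ by $\tau(g)$.

\begin{lemma}
\label{le:tree}
Let $g\in\mathcal O$ be non-trivial.
\begin{itemize}
\item[1)] The axis of $g$ projects onto a line $\ell_g\subset T$. If $\tau(g)>0$, this line is the axis of $g$ in $T$. If $\tau(g)=0$, it is the set of fixed points of $g$.
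\item[2)] If $\tau(g)=0$ and $Z(c)$ is the centralizer of $g$, then $c$ fixes $\ell_g$, and every translation of $\ell_g$ is induced by an element of $Z(c)\cap\mathcal O$.
\item[3)] Pointwise stabilizers of tripods are trivial. A non-trivial pointwise stabilizer of an arc is abelian and equals that of every subarc. A subgroup preserving a line is abelian and acts on it by translations.
\end{itemize}
\end{lemma}

\begin{proof}
Write $c=sc_0s^{-1}$ without cancellation, where $c_0$ is a root. The numbers $\mu(c_0^k)$ grow beyond every bound in steps of size at most $\mu(c_0)$. So the part of the axis that lies in $\mathcal O$ projects onto a line. The formula $d(z,gz)=\tau(g)+2d(z,\ell_g)$ is inherited from the Cayley tree. This gives 1). If $\tau(g)=0$ then $\mu(c_0)\ll N$, which gives 2).

Commuting non-trivial elements have the same line. If $g$ and $h$ do not commute, then $\ell_g\cap\ell_h$ has length at most $\tau(g)+\tau(h)$. Finally, a line preserved by $g$ is translated by $g^2$, possibly trivially, so it equals $\ell_{g^2}=\ell_g$. These observations and 1) imply 3).
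\end{proof}

\section{Diophantine sets and Sela's chain condition}
\label{se:dio}

Below $p,q,x,y$ denote tuples, and $U=1$, $V=1$ denote finite systems of equations. By $V\ne1$ we mean the negation of $V=1$. A system $V$ with coefficients in $F$ defines a family of {\em Diophantine sets}
$$D_q=\{x\mid \exists y\ V(q,x,y)=1\}.$$
When we work in $\FF$, the parameters $q$ are arbitrary elements of $\FF$. The empty set is Diophantine. So is the preimage of a Diophantine set under a map given by words with coefficients.

\medskip
{\bf Sela's chain condition \cite{Sel8}.} {\it Diophantine sets in $F$ are equational. That is, for every $V$ there is a bound on the length of strictly decreasing chains
$D_{q_1}\supsetneq D_{q_1}\cap D_{q_2}\supsetneq D_{q_1}\cap D_{q_2}\cap D_{q_3}\supsetneq\cdots$.}

\medskip
{\bf Reduction of formulas \cite[Section 2]{KM2}.} {\it Every formula with constants and with free variables $p$ is equivalent in $F$ to a Boolean combination of formulas}
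\begin{equation}\label{eq:conj}
\exists x\,\forall y\ \bigl(U(p,x)=1\ \&\ V(p,x,y)\ne1\bigr).
\end{equation}

For a given $V$ the chain condition is a first-order sentence, so it holds in $\FF$.

We call a subgroup $H$, with $F\le H\le\FF$, {\em dense} if it has the following property:
\begin{itemize}
\item if a system with coefficients in $H$ has a solution in $\FF$ outside a Diophantine set $D$, then it has a solution in $H$ outside $D$.
\end{itemize}
The parameters of $D$ are not required to lie in $H$. This will be important.

\begin{lemma}
\label{le:standard}
The subgroup $F$ is dense.
\end{lemma}

\begin{proof}
Let $U$ have coefficients in $F$. Apply the chain condition in $F$ to the sets $\{q\mid x\in D_q\}$, where $x$ runs over the solutions of $U$. We get solutions $x^{(1)},\ldots,x^{(m)}$ in $F$ such that every $D_q$ containing them contains all solutions. This is a first-order sentence, so it holds in $\FF$.
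\end{proof}

\begin{lemma}
\label{le:twist}
Let $X(z)$ be a tuple of words in $z$ with coefficients in $\FF$, let $Z(c)$ be a centralizer, and let $D$ be Diophantine. Suppose that $X(c^k)\notin D$ for some $k\in\ZZ$. Then every coset $k_0+\mathbb Z$ contains such a number $k$.
\end{lemma}

\begin{proof}
Put $E=\{k\mid X(c^k)\in D\}$ and $E_j=E\cap(E-1)\cap\cdots\cap(E-j)$. The sets $E-j$ correspond to the sets $\{z\mid [z,c]=1,\ X(zc^j)\in D\}$, which belong to one Diophantine family. So $E_j=E_{j+1}$ for some finite $j$. Then $k\in E_j$ implies $k+1\in E_j$.

If $k_0+\mathbb Z\subseteq E$, then $k_0\in E_j$, and by internal induction $E$ contains all $k\ge k_0$. By symmetry it contains all $k\le k_0$. This contradicts the hypothesis.
\end{proof}

\section{Products of subwords}
\label{se:sub}

Here we show that $H(b)$ is dense. The proof is a shortening argument for the length $|\cdot|_b$, arranged so that the shortened solution stays outside $D$.

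We first recall the structure theory in the form needed. Let $C\le L\le\mathcal O$ be finitely generated. Suppose that $C$ is non-abelian and fixes $o$, that $L$ does not fix $o$, and that $L$ is freely indecomposable relative to $C$. By Lemma \ref{le:tree} the point $o$ is the only fixed point of $C$. So $L$ has no fixed point, and its minimal subtree $T_L$ contains $o$. Part 3) of the lemma provides the hypotheses of the next result.

\medskip
{\bf Decomposition theorem \cite[Theorem 5.1]{Gui2}.} {\it The tree $T_L$ is covered by an invariant family of subtrees, called components. There are finitely many orbits of components, two components share at most one point, and every arc is covered by finitely many of them. The action on a component of its stabilizer is of one of three types:
\begin{itemize}
\item simplicial;
\item axial: an action on a line, with dense orbits and finitely generated image;
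\item of surface type: dual to an arational measured foliation on a compact surface.
\end{itemize}}

\medskip
The {\em skeleton} is the bipartite tree of components and of points lying in at least two components. The group $L$ acts on it minimally and $C$ fixes a vertex, so its edge stabilizers are non-trivial.

Let $Y$ be a surface component with stabilizer $S$. The non-trivial point stabilizers $S_z$ are exactly the boundary subgroups, and each of them fixes a single point of $Y$. The tree $Y$ is indecomposable, so it lies in one component of the decomposition for any larger group \cite[Section 1]{Gui2}. We also need the following.

\medskip
{\bf Shortening on a surface \cite[Section 5]{RS}, \cite[Section 4]{WR}.} {\it For every finite set $\Phi\subset S$ and every $\varepsilon>0$ there is an automorphism $a$ of $S$, acting on each boundary subgroup as a conjugation, such that some point of $Y$ is moved less than $\varepsilon$ by all elements of $a(\Phi)$.}

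\begin{lemma}
\label{le:short}
Let $U$ be a system with coefficients in $H=H(b)$, and let $D$ be a Diophantine set with parameters in $H$. If $U$ has a solution outside $D$, then it has one in $H$.
\end{lemma}

\begin{proof}
We run the argument twice: first for $D=\emptyset$ and all $b$, and then in general. The first run is used only in the last paragraph of the second.

By the Noetherian property we may add equations over $H$ to $U$ until its solution set is minimal among those not contained in $D$. Then
\begin{equation}\label{eq:min}
\text{all solutions outside $D$ satisfy the same equations over $H$.}
\end{equation}
The set of solutions outside $D$ is internal. Choose $x$ in it with the least value of $N=\sum_i|x_i|_b$. If $N$ is finite we are done, so assume that it is infinite, and consider $T=T(|\cdot|_b,N)$.

Let $C$ be generated by $F$, the coefficients of $U$ and the parameters of $D$, and put $L=\langle C,x\rangle$. The group $C$ fixes $o$, and $\sum_i d(o,x_io)=1$. Every homomorphism $L\to\FF$ that fixes $C$ sends $x$ to a solution of $U$.

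Suppose that $L=L_0\ast L_1$ with $C\le L_0$ and $L_1\neq1$. Homomorphisms $L_1\to\FF$ are the solutions of a finite system without coefficients. By Lemma \ref{le:standard} there is a homomorphism which fixes $L_0$, maps $L_1$ into $F$, and sends $x$ outside $D$. This contradicts (\ref{eq:min}), since $L_1\cap F=1$.

So the decomposition theorem applies to $L$. The translates of the segments $[o,x_io]$ cover $T_L$. We consider three cases.

\medskip
Case 1) There is an axial component. Its stabilizer is $A=A_0\oplus\langle z_1,\ldots,z_r\rangle$, where $A_0$ fixes the line and the second summand is free abelian of rank $r\ge2$. The adjacent edge groups of the skeleton lie in $A_0$. So $L=L_0\ast_{A_0}A$ with $C\le L_0$, after replacing the component by a translate.

Let $A\le Z(c)$. We may fix $L_0$ and send the $z_j$ to arbitrary elements of $Z(c)$. Applying Lemma \ref{le:twist} to $z_1,\ldots,z_r$ in turn, we send them to finite powers of $c$ while keeping the image of $x$ outside $D$. This homomorphism is not injective, contrary to (\ref{eq:min}).

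\medskip
Case 2) There is a non-degenerate simplicial component. Choose in it a small oriented arc $e$ which contains no branch point of $T_L$ and no point of $Lo$, and which is disjoint from its other translates. Its stabilizer is non-trivial, since $L$ has no free splitting relative to $C$. So this stabilizer lies in some $Z(c)$, and $e\subset\ell_c$.

For $g\in L$ let $g_1e,\ldots,g_me$ be the translates of $e$ crossed by $[o,go]$, in this order and with signs $\epsilon_1,\ldots,\epsilon_m$. For $z\in Z(c)$ the twist
$$
g\mapsto (g_1z^{\epsilon_1}g_1^{-1})\cdots(g_mz^{\epsilon_m}g_m^{-1})\,g
$$
is a homomorphism $L\to\FF$ that fixes $C$.

By Lemma \ref{le:tree} some $z=c^{k_0}$ translates $\ell_c$ by half the length of $e$, against the direction of $e$. The same is then true of $c^k$ for all $k\in k_0+\mathbb Z$. By the triangle inequality, such a twist reduces $d(o,go)$ by at least half the length of $e$ for each crossing. By Lemma \ref{le:twist} one of these twists sends $x$ outside $D$. This contradicts the choice of $N$.

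\medskip
Case 3) All non-degenerate components are of surface type. Let $Y=Y_1,\ldots,Y_n$ be the components that share an arc with some $[o,x_io]$. Call a finitely generated group $M$, with $L\le M\le\mathcal O$, {\em admissible} if it is freely indecomposable relative to $C$.

\medskip
Claim. For admissible $M$, each $Y_j$ is a surface component of $T_M$. The index of its stabilizer in $L$ inside its stabilizer in $M$ is bounded independently of $M$.

Indeed, $Y_j$ lies in a component $Y'$ of $T_M$, and the stabilizer $S_j$ of $Y_j$ in $L$ preserves $Y'$. The component $Y'$ is neither simplicial nor a line, so its stabilizer $S'$ is a surface group. The boundary subgroups of $S_j$ fix points, so they lie in boundary subgroups of $S'$. An embedding of surface groups of negative Euler characteristic which respects boundaries comes from a finite covering. Thus $[S':S_j]\le|\chi(S_j)|$. Both $Y_j$ and $Y'$ are minimal $S_j$-trees, so they coincide. This proves the claim.

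\medskip
It follows that each set $\{g\in M\mid gY=Y_j\}$ consists of a bounded number of cosets of $S_1$. Choose an admissible $M$ for which the total number of these cosets is maximal. Then these sets do not change when we pass to a larger admissible group. Let $S$ be the stabilizer of $Y$ in $M$.

Let $a$ be an automorphism of $S$ acting on the boundary subgroups as conjugations. For the points $z\in Y$ with $S_z\neq1$ choose $s_z\in S$ so that
$$
a(s)=s_zss_z^{-1}\quad (s\in S_z),\qquad s_{tz}=a(t)s_zt^{-1}\quad(t\in S).
$$
These choices give the usual extension of $a$ to an automorphism $\alpha$ of $M$, regarded as the fundamental group of a graph of groups. We normalize $\alpha$ to fix the stabilizer of $o$. Explicitly, suppose that $[o,go]$ crosses the translates $g_1Y,\ldots,g_mY$ in this order, entering $g_lY$ at $g_lz_l$ and leaving it at $g_lz_l'$. Then
\begin{equation}\label{eq:ext}
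\alpha(g)=u_1\cdots u_m\,g,\qquad u_l=g_l\,s_{z_l}^{-1}s_{z'_l}\,g_l^{-1}.
\end{equation}
The points $z_l,z_l'$ have non-trivial stabilizers in $S$, because they are vertices of the skeleton. (The point $o$ is such a vertex, since the non-abelian group $C$ cannot preserve a surface component through $o$.)

In (\ref{eq:ext}) a crossing of length $d(z_l,z_l')$ is replaced by a path of length $d(s_{z_l}z_l,s_{z_l'}z_l')$. The point $s_zz$ is the fixed point of $a(S_z)$ in $Y$. Apply shortening on a surface to generators of the finitely many groups $S_{z_l},S_{z_l'}$ that arise for $g=x_i$. We obtain $a$ for which all the new paths are arbitrarily short. Then $\sum_i d(o,\alpha(x_i)o)<1$, and so $\alpha(x)\in D$. For $D=\emptyset$ this is a contradiction.

In general $D=D_q$ with $q$ in $C$, and $V(q,\alpha(x),y)=1$ for some $y$. By the first run we may take $y$ in $H(b,\alpha(x))\le\mathcal O$. Let $M'$ be the smallest free factor of $\langle M,y\rangle$ containing $C$. It contains $M$ and is admissible. After retracting onto $M'$ we may assume that $y$ lies in $M'$. The same data $a,s_z$ define an automorphism $\alpha'$ of $M'$ that fixes $C$. By the choice of $M$, the segments $[o,x_io]$ cross the same translates of $Y$ for $M'$ as for $M$. So $\alpha'(x)=\alpha(x)$ by (\ref{eq:ext}). Therefore $V(q,x,\alpha'^{-1}(y))=1$, that is, $x\in D$. This contradiction proves the lemma.
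\end{proof}

\begin{lemma}
\label{le:hull}
For every finite tuple $b$ the subgroup $H(b)$ is dense.
\end{lemma}

\begin{proof}
Suppose that $U$ has a solution outside $D_q$, while all its solutions in $H(b)$ lie in $D_q$. We construct tuples $q^{(i)}$ and solutions $x^{(i)}$ of $U$ in $H(b)$, for $i=1,2,\ldots$, such that
$$
x^{(j)}\in D_{q^{(i)}}\quad(j<i),\qquad x^{(i)}\notin D_{q^{(i)}}.
$$
Given $x^{(1)},\ldots,x^{(i-1)}$, consider the system
$$
U(x)=1,\qquad V(q',x^{(j)},y^{(j)})=1\quad (j<i)
$$
in the unknowns $q',x,y^{(j)}$. It has a solution with $x\notin D_{q'}$, namely one with $q'=q$. The condition $x\in D_{q'}$ defines a Diophantine set without parameters. So Lemma \ref{le:short} supplies $q^{(i)}$ and $x^{(i)}$.

The successive intersections of the sets $\{q'\mid x^{(j)}\in D_{q'}\}$ now form an infinite strictly decreasing chain. This contradicts the chain condition.
\end{proof}

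\section{Closed subgroups}
\label{se:clo}

A subgroup $\Gamma$, with $F\le\Gamma\le\FF$, is {\em closed} if it is closed under $\wedge$, $\pi_k$, $\occ$ and $\pow$. For example, the values of all terms at a given tuple form a countable closed subgroup. We fix a closed subgroup $\Gamma$ and prove that it is dense.

An element $u\in\Gamma$ is cyclically reduced by conjugation with $u\wedge u^{-1}\in\Gamma$. If two roots $c,c'\in\Gamma$ are conjugate, then $\occ(c',c^2)\in\Gamma$ is a conjugator. Choose a set $R$ of representatives of the roots in $\Gamma$ up to conjugacy and inversion, and put
$$\hG=\langle\,\Gamma,\ Z(c)\ (c\in R)\,\rangle .$$
Then $\hG$ contains $Z(c)$ for every root $c\in\Gamma$. We call the elements of $\Gamma$ and of the groups $Z(c)$, $c\in R$, {\em atoms}. The next lemma is a variant of the big powers argument of G.~Baumslag \cite{Bau}.

\begin{lemma}
\label{le:normal}
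Let $c_1,\ldots,c_s\in R$ be distinct, with $|c_1|\le\cdots\le|c_s|$, and put $\Delta_s=\langle\Gamma,Z(c_1),\ldots,Z(c_s)\rangle$. Then:
\begin{itemize}
\item[1)] $\Delta_s=\Delta_{s-1}\ast_{\Gamma\cap Z(c_s)}Z(c_s)$ if $s\ge1$;
\item[2)] every element of $\Delta_s$ is a product, without cancellation, of finitely many atoms from $\Gamma,Z(c_1),\ldots,Z(c_s)$;
\item[3)] every element of $\Delta_s$ is conjugate in $\Delta_s$ to a cyclically reduced word.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $s$, the case $\Delta_0=\Gamma$ being clear. Put $c=c_s$ and $\Delta=\Delta_{s-1}$.

\medskip
Claim. For $\delta\in\Delta$, the longest prefix of $\delta$ of the form $c^m$ belongs to $\Gamma$.

We may assume that $m\geq 0$. The atoms of $\delta$ cut $c^m$ into finitely many parts. A part that comes from $Z(c_i)$, $i<s$, is shorter than $|c|+|c_i|\le2|c|$. Each of the other parts, except possibly the last, belongs to $\Gamma$.

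Suppose that the last part is a prefix of an atom $\gamma\in\Gamma$ and has length at least $2|c|$. Put $\gamma'=\occ(c,\gamma)^{-1}\gamma$. By the maximality of $m$, the length of this part differs by at most $2|c|$ from the length of $\gamma'\wedge\pow(c,\gamma)\in\Gamma$.

Hence $m$ differs by a finite number from a finite sum of numbers $\lfloor|\beta|/|c|\rfloor$ with $\beta\in\Gamma$. So $c^m$ is a product of the elements $\pow(c,\beta)$ and a finite power of $c$. This proves the claim. In particular, $\Delta\cap Z(c)=\Gamma\cap Z(c)$.

\medskip
By the claim, every $\delta\in\Delta\setminus Z(c)$ has the form $c^k\delta'c^l$, where $c^k,c^l\in\Gamma$ and $\delta'$ neither begins nor ends with $c^{\pm1}$. In a product $c^m\delta'c^n$, fewer than $|c|$ letters of each power cancel against $\delta'$. Fewer than $|c|$ further letters cancel against the other power, since $\delta'\notin Z(c)$.

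Now consider a product
$$
g=\delta_0c^{m_1}\delta_1\cdots c^{m_r}\delta_r,\qquad r\ge1,
$$
where $\delta_i\in\Delta$, $c^{m_i}\notin\Gamma$, and $\delta_i\notin Z(c)$ for $0<i<r$. Move the powers of $c$ at the adjacent ends of the $\delta_i$ into the factors $c^{m_i}$. These factors remain outside $\Gamma$, so their exponents are infinite. Then move two periods from each end of each $c^{m_i}$ back into its neighbour, and reduce the neighbours.

This writes $g$, without cancellation, as a product of elements of $\Delta$ and non-trivial powers of $c$. So $g\ne1$, and 1) and 2) follow.

An element of the amalgam is conjugate either into a factor or to a product $c^{m_1}\delta_1\cdots c^{m_r}\delta_r$ with all $c^{m_i}\notin\Gamma$ and all $\delta_i\notin Z(c)$. The same procedure, read cyclically, gives 3).
\end{proof}

The following lemma is the place where pattern matching replaces a search.

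\begin{lemma}
\label{le:overlap}
Let $N$ be infinite, and let $u,v\in\hG$ have length at most $N$. Suppose that $g\in\FF$ and that $g[1,u]\cap[1,v]$ has length at least $N/k$ for a finite $k$. Then $g\in\hG$.
\end{lemma}

\begin{proof}
Cut $u$ and $v$ into atoms by Lemma \ref{le:normal}. After increasing $k$ and multiplying $g$ on both sides by elements of $\hG$, we may assume that $u$ and $v$ are atoms and that the two segments overlap with the same orientation.

Suppose that neither atom is in $\Gamma$. Then they are powers of $c,c'\in R$ with infinite exponents, and the overlap is longer than $|c|+|c'|$. So $c=c'$ and $g\in Z(c)$.

Suppose that exactly one atom is in $\Gamma$, say $u\in\Gamma$ and $v=c^m$ with $c^{\pm1}\in R$ and $m>0$. Then $v$ is a prefix of $(\pow(c,u)c)^k\in\Gamma$, which has length $O(N)$. So, adjusting $N$ and $k$, we may assume that $u,v\in\Gamma$.

For any finite $n$, successive use of $\pi_n,\pi_{n-1},\ldots$ cuts a word of $\Gamma$ into $n$ almost equal parts which lie in $\Gamma$. Hence $u$ has prefixes $u_0$ and $u_0f$ in $\Gamma$ such that $g[u_0,u_0f]$ lies in the overlap and $|f|\ge N/(2k)$. Thus $f$ occurs in $v$ after the prefix $gu_0$. Likewise $v$ has a prefix $v_0\in\Gamma$ with
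$$0\le|gu_0|-|v_0|\le|f|/2.$$

Let $v_1=v_0\occ(f,v_0^{-1}v)\in\Gamma$. If $v_1=gu_0$ we are done. Otherwise let $v_1c$ be the prefix preceding the next occurrence of $f$. It is found by deleting one more letter and applying $\occ$ again, so $c\in\Gamma$.

Both $|c|$ and $|gu_0|-|v_1|$ are periods of $f$, and they are at most $|f|/2$. By the theorem of Fine and Wilf their greatest common divisor is a period too, and $f$ occurs at this distance from $v_1$. By the choice of $c$ it follows that $c$ is a root and that $gu_0=v_1c^m$ for some $m\in\ZZ$. Hence $g\in\hG$.
\end{proof}

\begin{lemma}
\label{le:conj}
Let $g_1,\ldots,g_m\in\hG$ be non-trivial, and let $N$ be the maximum of the numbers $\|g_i\|$ and $\|g_ig_j\|$. Then there is $\gamma\in\hG$ with $|\gamma^{-1}g_i\gamma|=O(N)$ for all $i$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:normal} we may assume that $g=g_1$ is cyclically reduced. The distance between the axes of $g_i$ and $g_j$ is at most $N/2$. By Helly's property of trees, some vertex lies within $N$ of all the axes. Hence some vertex $g^n$, $n\in\ZZ$, lies within $3N$ of all of them. Choose $|n|$ minimal; by symmetry assume that $n\ge0$. We have $|g^{-n}g_ig^n|\le7N$.

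If $|g^n|=O(N)$, take $\gamma=1$. Otherwise $n$ is infinite. By minimality, the axis of some $h=g_i$ is farther from $g^{n-1}$ than from $g^n$. So the path from $1$ to this axis passes through $g^{n-1}$, and $g^{n-1}$ is a prefix of $h$. Also $|h|\le2|g^n|+7N$. Therefore $g^{\lfloor n/2\rfloor}[1,h]\cap[1,h]$ has length at least $|h|/5$. By Lemma \ref{le:overlap} we get $g^{\lfloor n/2\rfloor}\in\hG$, and we may take $\gamma=g^n$.
\end{proof}

\begin{lemma}
\label{le:descent}
The subgroup $\hG$ is dense.
\end{lemma}

\begin{proof}
Let $U$ be a system with coefficients in $\hG$ which has a solution outside a Diophantine set $D$.

A {\em cocycle} on a $2$-complex is a labelling of its oriented edges by elements of $\FF$, such that opposite edges have inverse labels and the product around each $2$-cell is $1$. A {\em scheme} consists of:
\begin{itemize}
\item a finite connected $2$-complex $K=A\cup B$, where $A$ and $B$ are subcomplexes, $A\cap B$ is a graph, and the $2$-cells of $B$ are triangles;
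\item a cocycle on $A$ with labels in $\hG$;
\item a tuple $X$ of words in the edges of $K$, with coefficients in $\hG$.
\end{itemize}
We require that $X$ evaluates to a solution of $U$ on every extension of the cocycle to $K$, and that for some extension this solution lies outside $D$. Such an extension is called {\em good}.

To get a first scheme, introduce new unknowns so that all equations of $U$ have length three. Let $K=B$ have one vertex, a loop for each unknown and each coefficient, and a triangle for each equation. Let $A$ consist of the vertex and the loops of the coefficients. We now repeat the following three steps.

\medskip
Step 1. {\em Normalizing the labels of $A\cap B$.} Given elements $t_v\in\hG$ for the vertices $v$, we may replace the label $g$ of each edge $v\to v'$ by $t_v^{-1}gt_{v'}$ and adjust $X$ accordingly. The result is a scheme, and the labels of loops change only by conjugation.

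In each component of $A\cap B$, use such a change to make the labels of a spanning tree trivial. Then apply Lemma \ref{le:conj} to the remaining non-trivial labels. Let $b$ be the tuple of all labels of $A\cap B$. Either $b$ is trivial, and we put $N=0$, or
$$
|b_i|=O(N)\ \text{ for all } i,\qquad N=\|g\|\ \text{ for the label $g$ of a loop in } A\cap B .
$$
We call $N$ the {\em height} of the scheme.

\medskip
Step 2. {\em Choosing an extension.} Extensions of the cocycle are the solutions of a system whose only coefficients are the $b_i$. The condition $X\in D$ is Diophantine. By Lemma \ref{le:hull} there is a good extension whose labels on $B$ lie in $H(b)$.

If $N$ is finite then $H(b)=F$. In this case all labels lie in $\hG$, and $X$ is the required solution.

\medskip
Step 3. {\em Enlarging $A$.} Suppose that $N$ is infinite. Consider the group $\mathcal O$ and the tree $T=T(|\cdot|,N)$ for the ordinary length. Put $G=\hG\cap\mathcal O$, and let $T_G$ be the union of the segments $[o,\gamma o]$, $\gamma\in G$. This is a non-degenerate $G$-invariant subtree.

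By Lemma \ref{le:overlap}, if $g\in\mathcal O$ and $gT_G\cap T_G$ contains an arc, then $g\in G$. So the stabilizer of $T_G$ is $G$, and distinct translates of $T_G$ share at most one point.

Let $\mathcal F$ be the bipartite graph whose vertices are the points of $T$ and the translates of $T_G$, with edges given by incidence. It is a forest, since a cycle would give a locally injective closed path in $T$. If $u$ is a subword of some $b_i^{\pm1}$, then $[o,uo]$ lies in a translate of $T_G$. Letters fix $o$. Hence the orbit $H(b)o$ lies in one component of $\mathcal F$.

Let $\widetilde B$ be the universal cover of a component of $B$. Assign to its vertices elements $\phi(v)\in H(b)$ so that each edge $v\to v'$ has label $\phi(v)^{-1}\phi(v')$. Deck transformations act on these elements by left multiplication, through a homomorphism to $H(b)$.

Map $\widetilde B$ equivariantly to $\mathcal F$, sending $v$ to the point $\phi(v)o$, edges onto geodesics, and triangles onto tripods in the standard way. Cut $\widetilde B$ along the preimages of the midpoints of the edges of $\mathcal F$. These are Dunwoody's tracks; they meet each triangle in finitely many disjoint arcs. Subdivide the resulting polygons by diagonals. This gives a finite subdivision of $B$, and hence of $K$.

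Each cell now maps into the closed $\frac12$-neighbourhood of a vertex of $\mathcal F$. Let $B'$ be the union of the cells of $B$ that map into such a neighbourhood of a point of $T$. Let $A'$ be the union of $A$ and of the cells that map into such a neighbourhood of a translate of $T_G$. Then $K=A'\cup B'$, and $A'\cap B'$ is a graph.

A new vertex $v$ maps to the midpoint of an edge at some vertex $gT_G$. Choose $\phi(v)$ in the coset $gG$, equivariantly. The rule $\phi(v)^{-1}\phi(v')$ extends our good cocycle to the subdivision. All labels on $A'$ lie in $\hG$, for the following reasons.
\begin{itemize}
\item All vertices of a cell that maps near $gT_G$ have values of $\phi$ in $gG$.
\item An old edge of $A\cap B$ has end values $g$ and $g\gamma$ with $\gamma\in G$. If it is subdivided, it maps onto the path $go,\ gT_G,\ g\gamma o$. So all its vertices have values in $gG$.
\end{itemize}

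Keep these labels on $A'$, and rewrite $X$ in the new edges. Every extension from $A'$ induces an extension from $A$, and the extension we have is good. So we have a new scheme.

Every loop in $B'$ has a label conjugate to an element that fixes a point of $T$. The cyclically reduced length of such an element is $\ll N$. So the height of the new scheme, after Step 1, is $\ll N$.

\medskip
It remains to see that the process stops. The group $\pi_1(K)$ never changes; suppose it has $r$ generators. The complex $A$ only grows, and the labels of its loops keep their conjugacy classes.

Suppose that we meet infinite heights $N_1\gg\cdots\gg N_j$. A good extension for the last of these schemes gives a homomorphism $\pi_1(K)\to\FF$. Its image contains elements of cyclically reduced lengths $N_1,\ldots,N_j$. By Lemma \ref{le:scales} we have $j\le4r$. So a finite height is reached, and Step 2 finishes the proof.
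\end{proof}

\begin{theorem}
\label{th:dense}
Every closed subgroup $\Gamma$ of $\FF$ is dense.
\end{theorem}

\begin{proof}
Let a system $U$ with coefficients in $\Gamma$ have a solution outside $D$. By Lemma \ref{le:descent} it has such a solution $x$ in a group $\langle\Gamma,A_1,\ldots,A_s\rangle$. Here $A_i\le Z(c_i)$ is generated by $\Gamma\cap Z(c_i)$ and finitely many other elements, and the $c_i\in R$ are distinct. By Lemma \ref{le:normal} this group is obtained from $\Gamma$ by amalgamating the groups $A_i$ along the subgroups $\Gamma\cap Z(c_i)$.

If $c_i^{km}\in\Gamma$ for a finite $k\ge2$, then $c_i^m=\pi_k(c_i^{km})\in\Gamma$. Hence
$$A_i=(\Gamma\cap Z(c_i))\oplus\mathbb Z^{r_i}.$$
Sending a basis of each $\mathbb Z^{r_i}$ to arbitrary elements of $Z(c_i)$ defines a homomorphism which fixes $\Gamma$, and so takes $x$ to a solution of $U$. By Lemma \ref{le:twist} we can replace the basis elements, one at a time, by finite powers of the $c_i$ and stay outside $D$. The resulting solution lies in $\Gamma$.
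\end{proof}

\section{Verbal and definable sets}
\label{se:main}

We now return to the ordinary free group $F$.

\begin{theorem}
\label{th:terms}
Let $U(p,x)=1$ and $V(q,x,y)=1$ be systems with coefficients in $F$. One can compute finitely many tuples of terms $t_1,\ldots,t_m$ with the following property. For all tuples $p,q$ in $F$, the set
$$
\{x\mid U(p,x)=1\ \&\ \forall y\ V(q,x,y)\ne1\}
$$
is either empty or contains one of $t_1(p),\ldots,t_m(p)$.
\end{theorem}

\begin{proof}
Regard $p,q$ as new constants. Add to $\mathcal T$ the sentence that this set is non-empty and, for each tuple of terms $t$, the sentence that $t(p)$ does not belong to it.

If the resulting theory were consistent, it would have an $\aleph_1$-saturated model. In this model the values of the terms at $p$ form a closed subgroup, and this subgroup would not be dense. That contradicts Theorem \ref{th:dense}.

By compactness, $\mathcal T$ proves the assertion of the theorem for some finite list of tuples of terms. We find such a list by enumerating the consequences of $\mathcal T$. The assertion holds in $F$, because $\mathcal T$ is true.
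\end{proof}

\begin{theorem}
\label{th:qe}
Every formula $\varphi(p)$ of the language of groups, with constants from $F$, is equivalent in $F$ to a Boolean combination of equations $t(p)=1$, where the $t$ are terms. This combination can be computed from $\varphi$.
\end{theorem}

\begin{proof}
By the reduction quoted in Section \ref{se:dio}, the formula $\varphi$ is equivalent to a Boolean combination of formulas (\ref{eq:conj}). Such a combination can be found by a search, since the theory of $F$ is decidable. So it suffices to consider (\ref{eq:conj}).

Apply Theorem \ref{th:terms} to the system $V(p,x,y)=1$ in the unknowns $y$, with an inconsistent second system. We get tuples of terms $s_j$ such that $\exists y\ V(p,x,y)=1$ holds exactly when $V(p,x,s_j(p,x))=1$ for some $j$.

Apply the theorem again to $U$ and $V$, and put $q=p$. We get tuples of terms $t_i$ such that (\ref{eq:conj}) is equivalent to
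$$
\bigvee_i\Bigl(U(p,t_i(p))=1\ \ \&\ \ \bigwedge_j V\bigl(p,t_i(p),s_j(p,t_i(p))\bigr)\ne1\Bigr).
$$
This formula has the required form.
\end{proof}

\begin{theorem}
\label{th:linear}
Let $F$ be a non-abelian free group of finite rank, and let $P\subseteq F^n$ be defined by a first-order formula with constants. Then:
\begin{itemize}
\item[1)] $P$ is recognized in linear time by a deterministic multitape Turing machine;
\item[2)] membership in $P$ is decidable in polynomial time when the input words are given by straight-line programs.
\end{itemize}
Both algorithms can be computed from the formula.
\end{theorem}

\begin{proof}
By Theorem \ref{th:qe} it suffices to perform a fixed number of operations and to test some of the results for triviality.

Free reduction is done in linear time with a stack. The operations $\wedge$, $\pi_k$ and $\pow$ take a few passes over the tapes. The operation $\occ$ takes linear time on a multitape machine by \cite{FP}. The output of each operation has linear length. This gives 1).

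For words given by straight-line programs, lengths, prefixes, powers, equality and free reduction are computable in polynomial time \cite{Loh}. So is the existence of an occurrence of one word in another \cite{Jez}. Binary search then computes $\wedge$ and $\occ$. This gives 2).
\end{proof}

\begin{corollary}
\label{co:verbal}
For every word $w$ there are tuples of terms $t_1,\ldots,t_m$ such that
$$
w[F]=\{g\in F\mid g=w(t_i(g))\ \text{for some } i\}.
$$
In linear time one can decide whether $g\in w[F]$ and, if so, find a solution of $w(x)=g$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:terms} to the equation $w(x)p^{-1}=1$, with an inconsistent second system.
\end{proof}

Recall that the $w$-length of $g$ is the least number of elements of $w[F]^{\pm1}$ whose product is $g$.

\begin{corollary}
\label{co:length}
There are a computable function $f$ and an algorithm which, given $w$, $k$ and $g\in F$, decides in time $f(w,k)(|g|+1)$ whether the $w$-length of $g$ is at most $k$. In particular, commutator length in $F$ is fixed-parameter tractable.
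\end{corollary}

\begin{proof}
The elements of $w$-length at most $k$ are defined by a formula computable from $w$ and $k$. The constant in Theorem \ref{th:linear} is computable from the terms.
\end{proof}

The constant in Theorem \ref{th:linear} cannot be made small. This follows by combining two known results, one of which is again about verbal maps.

\begin{theorem}
\label{th:lower}
The first-order theory of $F$, even without constants, is not decidable in time bounded by a tower of exponentials of fixed height. Hence no algorithm decides whether $\varphi(p)$ holds in $F$ in time $f(|\varphi|)(|p|+1)$ with $f$ elementary recursive.
\end{theorem}

\begin{proof}
Improving a result of Ivanov, Lee \cite{Lee} constructed a word $v(x_1,\ldots,x_4)$ with the following properties. Its value on a tuple in $F$ is trivial only if the tuple generates a cyclic group. Two tuples on which it has the same non-trivial value are simultaneously conjugate.

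Let $a,b\in F$ be non-commuting elements. Their common centralizer is trivial, so the map $(x,y)\mapsto v(x,y,a,b)$ is an injection $F\times F\to F$. In other words, it is a pairing function.

By Ferrante and Rackoff \cite[Chapter 8]{FR}, the theory of a non-empty class of infinite sets with pairing functions is never elementary recursive. Consider the class obtained from all non-commuting pairs $a,b$. A sentence $\sigma$ belongs to its theory if and only if $F$ satisfies
$$
\forall a\,\forall b\ \bigl([a,b]\ne1\to\sigma^{v}\bigr),
$$
where $\sigma^v$ is obtained by writing $z=v(x,y,a,b)$ for the graph of the pairing function. This reduction takes polynomial time.
\end{proof}

\begin{remark}
Our proof finds the terms by a search, and gives no explicit upper bound on their number or size. We do not know whether a tower of exponentials whose height is linear in the length of the formula is enough. We also leave open whether Theorem \ref{th:linear} holds in all torsion-free hyperbolic groups.
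\end{remark}

\begin{thebibliography}{99}

\bibitem{Bau} Baumslag, G.: On generalised free products. Math. Z., 78, 423-438 (1962).

\bibitem{Bry} Bryant, R.M.: The verbal topology of a group. J. Algebra, 48, 340-346 (1977).

\bibitem{BK} Bulteau, L. and Komusiewicz, C.: Minimum common string partition parameterized by partition size is fixed-parameter tractable. In: Proc. SODA 2014, 102-121. SIAM (2014).

\bibitem{Cio} Ciobanu, L.: Polynomial-time complexity for instances of the endomorphism problem in free groups. Int. J. Algebra and Comput., 17, 289-328 (2007).

\bibitem{CDE} Ciobanu, L., Diekert, V. and Elder, M.: Solution sets for equations over free groups are EDT0L languages. Int. J. Algebra and Comput., 26, 843-886 (2016).

\bibitem{Dun} Dunwoody, M.J.: The accessibility of finitely presented groups. Invent. Math., 81, 449-457 (1985).

\bibitem{FR} Ferrante, J. and Rackoff, C.W.: The Computational Complexity of Logical Theories. Lecture Notes in Math., vol. 718, Springer, Berlin (1979).

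\bibitem{FP} Fischer, M.J. and Paterson, M.S.: String-matching and other products. In: Complexity of Computation, SIAM-AMS Proc., vol. 7, 113-125 (1974).

\bibitem{GL} Grigorchuk, R.I. and Lysionok, I.G.: A description of solutions of quadratic equations in hyperbolic groups. Int. J. Algebra and Comput., 2, 237-274 (1992).

\bibitem{Gui1} Guirardel, V.: Limit groups and groups acting freely on $\mathbb R^n$-trees. Geom. Topol., 8, 1427-1470 (2004).

\bibitem{Gui2} Guirardel, V.: Actions of finitely generated groups on $\mathbb R$-trees. Ann. Inst. Fourier, 58, 159-211 (2008).

\bibitem{Heu} Heuer, N.: Computing commutator length is hard. arXiv:2001.10230 (2020).

\bibitem{Jez} Je\.z, A.: Faster fully compressed pattern matching by recompression. ACM Trans. Algorithms, 11, Article 20 (2015).

\bibitem{KM1} Kharlampovich, O. and Myasnikov, A.: Elementary theory of free non-abelian groups. J. Algebra, 302, 451-552 (2006).

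\bibitem{KM2} Kharlampovich, O. and Myasnikov, A.: Definable sets in a hyperbolic group. Int. J. Algebra and Comput., 23, 91-110 (2013).

\bibitem{Lee} Lee, D.: On certain C-test words for free groups. J. Algebra, 247, 509-540 (2002).

\bibitem{Loh} Lohrey, M.: The Compressed Word Problem for Groups. Springer, New York (2014).

\bibitem{MR} Myasnikov, A. and Roman'kov, V.: On rationality of verbal subsets in a group. Theory Comput. Syst., 52, 587-598 (2013).

\bibitem{Ols} Ol'shanskii, A.Yu.: Diagrams of homomorphisms of surface groups. Siberian Math. J., 30, 961-979 (1989).

\bibitem{RS} Rips, E. and Sela, Z.: Structure and rigidity in hyperbolic groups I. Geom. Funct. Anal., 4, 337-371 (1994).

\bibitem{Sel3} Sela, Z.: Diophantine geometry over groups III: Rigid and solid solutions. Israel J. Math., 147, 1-73 (2005).

\bibitem{Sel6} Sela, Z.: Diophantine geometry over groups VI: The elementary theory of a free group. Geom. Funct. Anal., 16, 707-730 (2006).

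\bibitem{Sel8} Sela, Z.: Diophantine geometry over groups VIII: Stability. Ann. of Math., 177, 787-868 (2013).

\bibitem{WR} Weidmann, R. and Reinfeldt, C.: Makanin-Razborov diagrams for hyperbolic groups. Ann. Math. Blaise Pascal, 26, 119-208 (2019).

\bibitem{Wic} Wicks, M.J.: Commutators in free products. J. London Math. Soc., 37, 433-444 (1962).

\end{thebibliography}
\end{document}
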